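\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathfrak s}\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\CF}{\widehat{\mathit{CF}}}\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\HFR}{\widehat{\mathit{HFR}}}\newcommand{\HMR}{\widetilde{\mathit{HMR}}}
\newcommand{\SWF}{\mathit{SWF}}\newcommand{\ECH}{\mathit{ECH}}
\newcommand{\SpinC}{\mathrm{Spin}^c}\newcommand{\lk}{\operatorname{lk}}

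\title{Real Heegaard Floer homology and real monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the hat version of real Heegaard Floer homology and the tilde version of real monopole Floer homology are isomorphic, as ungraded vector spaces, for every real rational homology three-sphere and in every real $\SpinC$ structure. This covers the double branched covers of all knots. The main step is an equivariant form of the ordinary isomorphism between the two theories: we filter the chains on the Seiberg--Witten Floer spectrum so that the resulting cellular complex is the Floer complex of a nice Heegaard diagram.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Y$ be a closed, connected, oriented three-manifold, and let $\tau$ be an orientation-preserving involution whose fixed set $Y^\tau$ is a non-empty link. The pair $(Y,\tau)$ is called a real three-manifold. The main example is the double cover $\Sigma_2(K)$ of $S^3$ branched over a knot. Gauge theory attaches to such a pair the real monopole Floer homology of Li \cite{Li1} and, when $b_1(Y)=0$, the real Floer homotopy type $\SWF_R$ of Konno, Miyazawa and Taniguchi \cite{KMT}. Real gauge theory is behind Miyazawa's exotic projective planes in $S^4$ \cite{Mi} and the non-sliceness of cables of the figure-eight knot \cite{KPT}.

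On the symplectic side, Guth and Manolescu introduced real Heegaard Floer homology \cite{GM1} and proved that it is natural \cite{GM2}. It was designed as a computable model for the gauge theory, and its hat version is indeed algorithmic \cite{BGX,LO}. Whether it computes the same groups has remained open. The two are known to agree on $L$-spaces, where localization forces both to have rank one \cite{He}. The closest general results concern Euler characteristics for knots, which Srivastava \cite{Sr} and Li \cite{Li2} expressed, on the two sides, through the Alexander polynomial. The proofs of the ordinary isomorphism \cite{KLT,CGH1,T2} rest on generic choices, and do not directly give information about symmetries.

We work over $\F=\Z/2$. On a rational homology sphere, a $\SpinC$ structure $\s$ carries at most one real structure up to isomorphism; if it has one, we call $\s$ real. The real structure gives an involution $I$ of Manolescu's spectrum $\SWF(Y,\s)$ \cite{Ma}, with fixed set $\SWF_R(Y,\tau,\s)$. By a theorem of Xiao \cite{Xi}, the reduced homology of this fixed set is the tilde version $\HMR$ of Li's theory, that is, the homology of the cone of its degree $-1$ module map.

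\begin{thm}\label{thm:main}
Let $(Y,\tau)$ be a real rational homology sphere. For every $w\in Y^\tau$ and every real $\SpinC$ structure $\s$, there are isomorphisms of $\F$-vector spaces
\[
\HFR(Y,\tau,w,\s)\;\cong\;\widetilde H_*(\SWF_R(Y,\tau,\s))\;\cong\;\HMR(Y,\tau,\s).
\]
\end{thm}

The first isomorphism is an equality of total dimensions. We do not compare gradings or the other flavors of the two theories, and we do not treat $b_1>0$.

Theorem~\ref{thm:main} comes from a statement about the ordinary theories. For a nice real Heegaard diagram $\cH$, let $R$ be the chain involution of $\CF(\cH,\s)$ that applies $\tau$ to each generator. On homology it is the composition $\iota_*\tau_*$ of $\tau_*$ with conjugation \cite{He,BGX}.

\begin{thm}\label{thm:equiv}
In the setting of Theorem~\ref{thm:main}:
\begin{enumerate}
\item there is an ungraded isomorphism $\HF(Y,\s)\cong\widetilde H_*(\SWF(Y,\s))$ that takes $R_*$ to $I_*$;
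\item $\dim\widetilde H_*(\SWF_R(Y,\tau,\s))=\dim H\bigl(\CF(\cH,\s),\,\partial+1+R\bigr)$.
\end{enumerate}
\end{thm}

Information now passes in both directions. Here is one consequence of each kind. The second uses the zero-surgery invariance of $\SWF_R$, due to Miyazawa, Park and Taniguchi \cite{MPT}.

\begin{cor}
The dimension of $\HMR(Y,\tau,\s)$ is algorithmically computable for real rational homology spheres.
\end{cor}

\begin{cor}
If $\s_0$ is the spin structure on $\Sigma_2(K)$, then $\dim\HFR(\Sigma_2(K),\tau,\s_0)$ depends only on the oriented manifold $S^3_0(K)$.
\end{cor}

The proof never counts real monopoles. Symmetric data are used only for compactness statements, which need no transversality. All counts are made with generic data, and the Conley index carries information between the two.

In Section~\ref{sec:nice} we show that a positive domain in a nice diagram decomposes into bigons and rectangles. We also rewrite Hendricks's localization theorem \cite{He} for nice diagrams.

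In Section~\ref{sec:contact} we construct a real contact form for which the vertical arcs through the regions of $\cH$ are Reeb chords. These arcs filter the sutured embedded contact homology (ECH) complex, and we recover $\CF(\cH,\s)$ from the filtration using a theorem of Colin, Ghiggini and Honda \cite{CGH2}. The idea of isolating Heegaard generators by drilling out these arcs is due to Baldwin, Li and Ye \cite{BLY}; related filtrations appear in \cite{KLT}.

In Section~\ref{sec:closing} we insert the sutured manifold into a thin ellipsoid, and show that the sutured complex accounts for the cone of the $U$ map.

In Section~\ref{sec:sw} we use the work of Taubes to realize the filtration equivariantly in the Seiberg--Witten flow. Taubes's perturbation was previously combined with Manolescu's spectrum by Roso \cite{Ro}.

Section~\ref{sec:proof} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:equiv}.

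\section{Nice diagrams}\label{sec:nice}

Fix $(Y,\tau,w,\s)$. By \cite{BGX} there is a nice real Heegaard diagram $\cH=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,w)$. Thus $\tau$ reverses the orientation of $\Sigma$ and exchanges $\boldsymbol\alpha$ with $\boldsymbol\beta$, and every region not containing $w$ is a bigon or a square. All generators below belong to $\s$. Since $b_1(Y)=0$, two generators are joined by a unique domain $D(\x,\y)$ with multiplicity zero at $w$. We call it \emph{elementary} if it is an empty embedded bigon or rectangle. Elementary domains have index one, and they give the differential of $\CF(\cH,\s)$ \cite{SW}.

\subsection{Positive domains}

A \emph{box} is a cellular map from a lattice rectangle in $\R^2$ to $\Sigma$ that sends horizontal edges to $\boldsymbol\alpha$, vertical edges to $\boldsymbol\beta$, and unit cells to regions missing $w$. A cell maps to a square region by its characteristic map, and to a bigon as the quotient by a half-turn. Away from the centers of the latter cells, the map is required to be a local embedding. We fix the orientation of boxes so that a domain $D$ from $\x$ to $\y$ satisfies
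\begin{equation}\label{eq:corner}
D(\mathrm{NE})+D(\mathrm{SW})-D(\mathrm{NW})-D(\mathrm{SE})=\#\{\x\text{-points in }W\}-\#\{\y\text{-points in }W\}
\end{equation}
when $W$ is a lattice point. Here an $\x$-point is a lattice point mapping to a coordinate of $\x$. By summation, \eqref{eq:corner} holds for every closed lattice rectangle $W$ in a box, possibly degenerate, if the left side refers to the outer quadrants at the four corners of $W$.

The image of a lattice point comes with a \emph{frame}, namely a direction along $\boldsymbol\alpha$. Two boxes that agree at a framed point agree on their overlap. A box extends by a row or column whenever the regions along the corresponding side miss $w$.

A box is injective on each horizontal lattice line. Otherwise part of an adjacent row would close up, giving a set of regions that misses $w$ and is closed under crossing $\beta$ edges; but $\Sigma\setminus\boldsymbol\alpha$ is connected. The same holds for vertical lines. Hence boxes have bounded size, and each lattice line of a box contains at most one $\x$-point.

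\begin{lemma}\label{lem:decomp}
Every non-zero positive domain $D=D(\x,\y)$ is a composite of elementary domains. In particular, it has positive index.
\end{lemma}

\begin{proof}
It suffices to find an elementary domain $D'\le D$ starting at $\x$. An \emph{$\x$-box} is a box in the support of $D$ whose SW and NE corners are $\x$-points. It is \emph{periodic} if these two corners have the same framed image.

\emph{Step 1: there is an $\x$-box.} This is Sarkar's argument for grids \cite{Sa}. At a point of $\x\setminus\y$, equation~\eqref{eq:corner} gives a frame with $D(\mathrm{NE})>0$. Take a maximal box $[0,a]\times[0,b]$ in the support with this SW corner. Then $D$ vanishes above some edge $[c-1,c]\times\{b\}$ and to the right of some edge $\{a\}\times[r-1,r]$. By \eqref{eq:corner}, the rectangle $[c,a]\times[r,b]$ contains an $\x$-point.

\emph{Step 2: there is a non-periodic $\x$-box.} Suppose not. Choose an $\x$-box $[0,a]\times[0,b]$ of least width, put $v=(a,b)$, and extend the box to a maximal one of the form $Q=[0,a]\times[-m,h]$ in the support. An $\x$-point of $Q$ other than $0$ and $v$ would span a narrower $\x$-box with one of them, so there is none. By periodicity, $Q$ glues to its copy $Q+v$.

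The domain vanishes above some edge $[c-1,c]\times\{h\}$ of $Q$ and below some edge $[c',c'+1]\times\{-m\}$. Consider
\[
W=[c,a+c']\times[b-m,h]\subset Q\cup(Q+v).
\]
Its outer NW and SE multiplicities are zero. Its outer SW quadrant lies in $Q$ and its outer NE quadrant lies in $Q+v$, so these multiplicities are positive. By \eqref{eq:corner}, $W$ contains two $\x$-points. But it can contain only $v$.

\emph{Step 3: embeddedness.} Let $Q=[0,a]\times[0,b]$ be a non-periodic $\x$-box of least height. A third $\x$-point would split off two shorter $\x$-boxes, not both periodic. So $Q$ has exactly two.

Suppose that distinct points $p,p'\in Q$ have the same image. Comparing frames gives a translation or half-turn $g$, with $g(p)=p'$, such that $Q$ and its copy $gQ$ agree on their overlap. As a set, $gQ=Q+(i,j)$. Exchanging the two copies if necessary, we have $i>0$, or else $i=0$ and $j\ge0$. We exclude all cases except $(i,j)=(0,0)$.

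If $j\geq 0$ and $(i,j)\ne(0,0)$, then $(i,j)$ is an $\x$-point of $Q$, so it is $(a,b)$. A translation would make $Q$ periodic, and a half-turn would give $p=p'$.

If $j=-b$, a half-turn contradicts injectivity along the bottom side. A translation makes the top and bottom run along one $\alpha$ circle in the same direction, so that $Q$ is periodic.

If $-b<j<0$, then $[0,a+i]\times[0,b+j]\subset Q\cup gQ$ is a shorter $\x$-box. Its NE corner is a copy either of the NE corner of $Q$, or of the SW corner with the opposite frame. It is therefore non-periodic, a contradiction.

Thus $Q$ either embeds, or embeds after dividing by its central half-turn. Its image is the required rectangle or bigon.
\end{proof}

\begin{lemma}\label{lem:isolate}
If $D(\x,\y)$ is elementary and $D(\x,\mathbf z)$ is supported in it, then $\mathbf z\in\{\x,\y\}$.
\end{lemma}

\begin{proof}
Parametrize $D(\x,\y)$ by a box as above. Apply \eqref{eq:corner} to $D(\x,\mathbf z)$ and a full horizontal or vertical lattice line of the box. The left side vanishes, so the line has as many $\mathbf z$-points as $\x$-points. Hence the $\mathbf z$-points are two opposite corners. Outside the image of the box, $\mathbf z$ agrees with $\x$.
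\end{proof}

\subsection{Localization}

The following is essentially contained in \cite{He}; compare \cite[Section 5.2]{HLS} and \cite[Section 9]{LO}.

\begin{prop}\label{prop:hendricks}
We have $\dim\HFR(Y,\tau,w,\s)=\dim H(\CF(\cH,\s),\partial+1+R)$.
\end{prop}

\begin{proof}
Let $N$ be the symmetric product of $\Sigma\setminus\{w\}$. Hendricks considers the Lagrangians $\mathbb T_\alpha\times\mathbb T_\beta$ and the diagonal in $N\times N^-$, with the involution $(p,p')\mapsto(Rp',Rp)$. She proves that their equivariant Floer cohomology, with the equivariant variable $q$ inverted, has rank $\dim\HFR$ in each real $\SpinC$ structure \cite[Theorems 1.1 and 1.2]{He}.

The equivariant differential is $\sum q^kd_k$, where $d_k$ counts strips of index $1-k$ for families of almost complex structures parametrized by flow lines in $S^\infty$ \cite{SS}. No individual member of these families has to be symmetric. We may therefore take them to be split, so that strips unfold to strips in $N$, and to be standard near the divisor over one point of each region. All strips then have positive domains. By Lemma~\ref{lem:decomp}, those of index at most zero are constant. They contribute $1+R$ to $d_1$, and $d_k=0$ for $k>1$. So the differential is the transpose of $\partial+q(1+R)$.
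\end{proof}

\section{A real contact form adapted to the diagram}\label{sec:contact}

A contact form is \emph{real} if $\tau^*\lambda=-\lambda$. Such forms exist on all real three-manifolds \cite{CO}, but we need some control on the dynamics. Our model is $\mathbb C\times\R$, with coordinates $(\zeta,t)$, $\zeta=x+iy$, and with
\[
\lambda_0=dt+\kappa,\qquad \kappa=\tfrac12(x\,dy-y\,dx),\qquad \tau(\zeta,t)=(\bar\zeta,-t).
\]
Let $Q=\mathbb D\times[-1,1]$, where $\mathbb D$ is the disk of radius two.

Let $M$ be the sutured manifold obtained from $Y$ by removing a ball around $w$. Choose a $\tau$-invariant set of points $z_1,\dots,z_n$, one in each region missing $w$. Let $T_i\subset M$ be the vertical arc through $z_i$, oriented from $R_-$ to $R_+$, with meridian $\mu_i$, and let $T=\bigcup T_i$. We identify a neighborhood of $\partial M\cup T$ equivariantly with a neighborhood of $\partial Q\cup\bigcup(\{\zeta_i\}\times[-1,1])$, for a conjugation-invariant set of points $\zeta_i$. To do so, make the identification along the suture and on the lower half, and extend by $\tau$.

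Since $H_2(M)=0$, the kernel of $H_1(M\setminus T)\to H_1(Y)$ is free on the $\mu_i$. Let $\ell\in H^1(M\setminus T;\Z)$ be the primitive class taking the same positive value on all $\mu_i$. Then $\tau^*\ell=-\ell$. (If $n=0$, take $\ell=0$ and omit the surface $F$ below.)

\subsection{Construction}

\begin{lemma}\label{lem:generic}
Let $\lambda$ be real and let $V$ be an invariant open set. For a generic invariant function $f$ vanishing to infinite order outside $V$, all closed orbits of $e^f\lambda$ that meet $V$ are nondegenerate.
\end{lemma}

\begin{proof}
For an orbit $\gamma$ disjoint from $\tau\gamma$, use the usual perturbations near a point of $\gamma\cap V$ and copy them by $\tau$. If $\tau\gamma=\gamma$, then $\gamma$ is the double of a Reeb chord of the Legendrian $Y^\tau$, and the interior of this chord is disjoint from its image. The same perturbations make such chords nondegenerate, hence isolated and stable. Given one, multiply $\lambda$ by $1+\delta f$, where $f\geq0$ is invariant, vanishes along $\gamma$, and has positive definite normal Hessian somewhere on $\gamma$. The orbit is unchanged, and its linearized return map traces a positive path in $\mathrm{Sp}(2,\R)$. For generic $\delta$, no eigenvalue is a root of unity.
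\end{proof}

\begin{prop}\label{prop:form}
There is a nondegenerate real contact form $\lambda_M$ on $M$, equal to $\lambda_0$ near $\partial M\cup T$, such that $\ell(\gamma)\ge0$ for every closed Reeb orbit $\gamma$.
\end{prop}

\begin{proof}
Let $M'$ be the complement of thin standard tubes around $T$.

\emph{Step 1: a surface.} Choose an anti-invariant closed form $\eta_1$ representing $\ell$, and an anti-invariant function $u$ equal to $t$ near $\partial M'$. Put $\eta=\eta_1+c\,du$. For large $c$ we have $\eta(\partial_t)>0$ near $\partial M'$. Moreover, if $\tilde\lambda$ is any one-form extending $\lambda_0$, then
\[
\int_{M'}\eta\wedge d\tilde\lambda=\mathrm{const}+c\int_{\partial M'}t\,d\kappa>0.
\]
Write $\eta=df$, where $f\colon M'\to\R/\Z$ and $f\circ\tau=-f$. By the coarea formula, there is a regular level $F$, disjoint from $\tau F$, with $\int_{\partial F}\lambda_0>0$.

If a component of $M'\setminus(F\cup\tau F)$ meets two components of $F$, it meets them from the same side. Join them by a tube disjoint from its image, and do the same for $\tau F$. When this process stops, the dual graph of $F\cup\tau F$ has valence at most two. Since $\ell\neq0$, it is a coherently oriented cycle whose edges alternate between $F$ and $\tau F$. Since $\ell$ is primitive, it has two edges. Thus $F$ is connected, and the complement consists of two connected invariant pieces.

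\emph{Step 2: a vector field.} Take a generic vector field $v$ with $\tau_*v=-v$, equal to $\partial_t$ near $\partial M'$ and positively transverse to $F$. Its zeros come in pairs $\{p,\tau p\}$ with opposite indices. Two pairs in the same piece can be cancelled along an arc and its image. In a piece that meets $Y^\tau$ we can also create a single pair, using the gradient of $xy+t^3+\delta t$ as a local model. At least one piece meets $Y^\tau$. Finally, adding a trivial handle to $F$ and to $\tau F$ creates one zero on each side of each surface, hence one pair in each piece. We can therefore arrange that $v$ has no zeros.

\emph{Step 3: the form.} Since $F$ is connected and $\int_{\partial F}\lambda_0>0$, the restriction of $\lambda_0$ to a thin collar of $\partial F$ extends to a primitive $\kappa_F$ of an area form on $F$. Near $F$, take the contact form $dt'+\kappa_F$, where $t'$ is the flow time of $v$. It agrees with $\lambda_0$ near $\partial M'$, and its Reeb field is $v$. Transport it to $\tau F$. Near $Y^\tau$, choose equivariant coordinates with $v=\partial_t$ along the axis, and take $dt-y\,dx$. This matches $\lambda_0$ at the ends, after substituting $t+xy/2$ for $t$.

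Cover the rest by finitely many balls, each disjoint from its image. By the relative $h$-principle \cite{El}, \cite[Theorem 1.1]{BEM}, a cooriented plane field that is contact near a closed set is homotopic, relative to that set, to a contact structure. Starting with an invariant plane field transverse to $v$, apply this in one ball at a time, cutting off the homotopy near the edge of the ball and copying it by $\tau$. Choose a contact form extending the ones already defined, and replace it by $\frac12(\lambda-\tau^*\lambda)$. Lemma~\ref{lem:generic} makes it nondegenerate. Its Reeb field is positively transverse to $F$, which is dual to $\ell$.
\end{proof}

\subsection{The filtered complex}

We refer to \cite{Hu1} for ECH and to \cite{CGHH} for its sutured version. Write $\s=\s_\xi+\mathrm{PD}(\Gamma)$, where $\xi=\ker\lambda_M$ and $\Gamma\in H_1(Y)$. The completion of $M$ is obtained by gluing in $(\mathbb C\times\R)\setminus Q$. Let $J$ be a generic admissible almost complex structure on its symplectization that lifts the complex structure of $\mathbb C$ near $\partial M\cup T$ and outside $M$.

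If $s$ is the symplectization coordinate, then $\zeta$ and $s-|\zeta|^2/4+it$ are holomorphic in this standard region. A vertical line outside $\mathbb D\times\R$ can be moved to infinity, so by positivity of intersections holomorphic curves miss it. The maximum principle for $t$ then confines them to $\R\times M$. Let $\cC$ be the ECH complex in the class $\Gamma$.

Let $\cA\subset H_1(M\setminus T)$ be the preimage of $\Gamma$. Order it by declaring $A\ge A'$ when $A-A'$ is a non-negative combination of the $\mu_i$. The involution $\bar A=-\tau_*A$ preserves this order. A holomorphic current $u$ from $\Theta$ to $\Theta'$ satisfies
\[
[\Theta]-[\Theta']=\sum_i\bigl(u\cdot(\R\times T_i)\bigr)\mu_i\ge0 .
\]
Hence every order-convex set $\Omega\subset\cA$ determines a subquotient $\cC(\Omega)$. By Proposition~\ref{prop:form}, its filtration by $\ell$ is bounded below. We obtain a convergent spectral sequence
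\begin{equation}\label{eq:ss}
\bigoplus_{A\in\Omega}H(\cC(\{A\}))\Longrightarrow H(\cC(\Omega)).
\end{equation}

A generator $\x$ defines a relative $\SpinC$ structure on the sutured complement of $T$, which we write as $\s_\xi+\mathrm{PD}(A(\x))$ with $A(\x)\in\cA$. For one of the two orientations of $\Sigma$ we have
\begin{equation}\label{eq:A}
A(\x)-A(\y)=\sum_i n_{z_i}(D(\x,\y))\,\mu_i .
\end{equation}
We use this orientation from now on, and denote the Floer complex by $\CF$. Reversing the orientation dualizes the complex, which does not affect the statement of Theorem~\ref{thm:equiv}. By \eqref{eq:A}, the map $\x\mapsto A(\x)$ is injective, and there are subquotients $\CF(\Omega)$ as well.

\begin{lemma}\label{lem:cgh}
If $\Omega$ is a coset of $\langle\mu_i:i\in S\rangle$ for some $S\subset\{1,\dots,n\}$, then $\dim H(\cC(\Omega))=\dim H(\CF(\Omega))$.
\end{lemma}

\begin{proof}
For $i\notin S$, replace a thin tube around $T_i$ by (annulus)$\times[-1,1]$, extending $\kappa$ over the annulus so that its Liouville field points out of the free boundary. This gives a sutured contact manifold $M_S$ with the same closed orbits as $M$. Curves in its completion miss the vertical lines over the annuli, since these can be moved to infinity. Likewise, curves in $M$ with $u\cdot(\R\times T_i)=0$ miss the tube. So $\cC(\Omega)$ is the ECH complex of $M_S$ in one homology class. Puncturing $\cH$ at $w$ and at the $z_i$ with $i\notin S$ gives a diagram for $M_S$, and $\CF(\Omega)$ is its complex, up to duality, in the corresponding relative $\SpinC$ structure.

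Colin, Ghiggini and Honda \cite{CGH2} prove that the ECH of a sutured contact manifold $N$ is isomorphic to the sutured Floer homology of $-N$. If the suture is connected and $\psi\colon R_+\to R_-$ is a diffeomorphism standard near the boundary, they prove that this holds separately for each coset of
\[
K_\psi=\ker\bigl(H_1(N)\to H_1(N/\psi)\bigr),
\]
with a class $c$ corresponding to $\s_\xi+\mathrm{PD}(c)$.

Form $N$ from $M_S$ by joining each new suture to the outer one with a product one-handle. This changes neither homology. Let $\psi$ be the evident identification composed with $m$ Dehn twists about each $\mu_i$, $i\notin S$. Then $K_\psi$ is spanned by classes $k_i\pm m\mu_i$, with $k_i$ independent of $m$. Both homologies are supported in finitely many classes, and for large $m$ these lie in distinct cosets of $K_\psi$.
\end{proof}

Taking $S=\emptyset$, we see that $H(\cC(\{A\}))$ vanishes unless $A=A(\x)$ for a generator $\x$. In that case it has one non-zero element $e_\x$, whose ECH degree we call $g(\x)$. Define a downward closed set
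\[
\Lambda_k=\cA\setminus\{A: A\ge A(\x)\text{ for some }\x\text{ with }g(\x)>k\}.
\]

\begin{prop}\label{prop:cellular}
The complex $\cC(\Lambda_k)$ is acyclic for $k\ll0$ and equals $\cC$ for $k\gg0$. The homology of $\cC(\Lambda_k\setminus\Lambda_{k-1})$ lies in degree $k$ and has basis $\{e_\x:g(\x)=k\}$. With the connecting homomorphisms, these groups form a complex that is isomorphic to $\CF$ by $e_\x\mapsto\x$.
\end{prop}

\begin{proof}
Suppose $D(\x,\y)$ is elementary. Let $S$ index its regions, and let $\Omega$ be the coset containing $A(\x)$. By Lemma~\ref{lem:isolate}, $\CF(\Omega)$ is the acyclic complex $\x\mapsto\y$. So $\cC(\Omega)$ is acyclic by Lemma~\ref{lem:cgh}, and \eqref{eq:ss} gives $g(\x)=g(\y)+1$. The subquotient for the interval $[A(\y),A(\x)]$ is acyclic too, since it is obtained from $\cC(\Omega)$ by discarding acyclic pieces.

Lemma~\ref{lem:decomp} now shows that $g(\x)-g(\y)$ is the index of $D(\x,\y)$ whenever this domain is positive. Hence $A(\x)\in\Lambda_k$ exactly when $g(\x)\le k$. If $g(\x)=k$, then $A(\x)$ is minimal in $\Lambda_k\setminus\Lambda_{k-1}$. These minimal classes span a subcomplex with acyclic quotient, by \eqref{eq:ss}. This proves the first two assertions.

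Let $g(\x)=k$ and $g(\y)=k-1$. The coefficient of $e_\y$ in the boundary of $e_\x$ is read off by projecting to the classes $A\ge A(\y)$. It vanishes unless $A(\x)\ge A(\y)$. In that case $D(\x,\y)$ is positive of index one, hence elementary. The coefficient is then the connecting map of the acyclic interval $[A(\y),A(\x)]$, so it equals one.
\end{proof}

\section{Closing up}\label{sec:closing}

It is known that $H(\cC)$ is isomorphic to the homology of the cone of $U$ on the ECH complex of $Y$ \cite[Theorem 10.3.1]{CGH0}. We need this isomorphism to come from an inclusion of orbit sets, for a real contact form on $Y$.

\subsection{The closed contact form}

For irrational $\theta\in(0,1)$, consider the ellipsoid $\pi|u_1|^2/\theta+\pi|u_2|^2=1$, with its standard contact form and complex conjugation. Its simple closed orbits are $B=\{u_2=0\}$ and $B'=\{u_1=0\}$. They have actions $\theta$ and $1$, and rotation numbers $\theta$ and $1/\theta$. The complement of $B$, with its form and involution, is
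\[
\{\pi|\zeta|^2<\theta\}\times\R\,\big/\,(\zeta,t+1)\sim(e^{2\pi i/\theta}\zeta,t),\qquad \lambda_0=dt+\kappa .
\]
We distinguish the \emph{slab} $\{|t|\le\frac18\}$ and the open sets
\[
N=\{\tfrac18<|t|<\tfrac38\},\qquad O=\{\tfrac38<t<\tfrac58\}.
\]
Fix $0<r_1<\zeta_0<r_2<r_3<\sqrt{\theta/\pi}$. Put $O'=O\cap\{r_1<|\zeta|<r_2\}$ and $V_B=\{|\zeta|\ge r_3\}\cup B$.

The map $(\zeta,t)\mapsto(\zeta+\zeta_0,t-\zeta_0y/2)$ is an equivariant Darboux chart on a small ball in the slab, lying over $\{r_1<|\zeta|<r_2\}$. In this chart let $\delta_\epsilon(\zeta,t)=(\epsilon\zeta,\epsilon^2t)$. For $0<\epsilon\le\epsilon_0$, replace $\delta_\epsilon Q$ by $(M,\epsilon^2\lambda_M)$. The result is $(Y,\tau)$ with a real contact form $\lambda^\epsilon$. A superscript $L$ on an ECH group or complex denotes the part of action less than $L$.

\begin{lemma}\label{lem:uniform}
There are a number $L_0>1$ and a $C^\infty$-neighborhood of zero, both independent of $\epsilon$, with the following property. If $\lambda$ is nondegenerate and $\lambda-\lambda^\epsilon$ lies in this neighborhood and vanishes outside $O'$, then $\ECH^{L_0}(\lambda)\to\ECH(\lambda)$ is surjective on $\ker U$ and on $\operatorname{coker}U$.
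\end{lemma}

\begin{proof}
In the Darboux chart, the dilations $\delta_{e^a}$ have contact Hamiltonian $2t$. Let $\rho=(|\zeta|^4+t^2)^{1/4}$. Choose $\chi(\rho)$ equal to zero near $\delta_{\epsilon_0}Q$, equal to one near the edge of the chart, and strictly increasing in between. Along the contact flow $\phi_a$ of $2t\chi$ we have $\dot\rho=\chi\rho$. The map $\delta_{e^{-a}}\circ\phi_a$ is a dilation near $\delta_{\epsilon_0}Q$ and the identity near the edge. For $e^{-a}=\epsilon/\epsilon_0$ it therefore extends to a contactomorphism from $(Y,\lambda^{\epsilon_0})$ to $(Y,\lambda^\epsilon)$.

The logarithm of its conformal factor is the integral of $2(\chi-1)+2t\,\partial_t\chi$ along a trajectory. The integrand is zero where $\chi=1$ and negative where $\chi$ is small. A trajectory spends a bounded time in the remaining region. So the factor is bounded above, uniformly in $\epsilon$. By Gray's theorem the same holds for small perturbations in $O'$.

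Thus all the forms $\lambda$ are, up to contactomorphism, smaller than one nondegenerate form $\lambda_*$. The kernel and cokernel of $U$ are finite dimensional, because $Y$ is a rational homology sphere. For large $L_0$, the map $\ECH^{L_0}(\lambda_*)\to\ECH(\lambda_*)\cong\ECH(\lambda)$ is then surjective on both. It factors $U$-equivariantly through $\ECH^{L_0}(\lambda)$, by the cobordism maps of \cite[Theorem 1.9]{HT} and \cite{Hu3}.
\end{proof}

\begin{lemma}\label{lem:closed}
There is a real form $\lambda$ as in Lemma~\ref{lem:uniform} such that:
\begin{enumerate}
\item every simple closed orbit, other than $B$, $B'$ and those in $M$, has linking number greater than $2L_0$ with $B$;
\item each $T_i$ lies on a closed orbit $K_i$ with $K_i\cap M=T_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add a small real form $\chi(t)H(|\zeta|)\,dt$, supported in $O'$, that makes the return map a rotation of finite order $q$ near $|\zeta|=\zeta_0$. Since $\theta$ is irrational, we may assume that there are no points of period at most $2L_0$ with $r_1\le|\zeta|\le r_2$. Take $\epsilon$ so small that the $q$ rotated copies of $\zeta_0+\epsilon\mathbb D$ are disjoint. Then (1) and (2) hold. Make the $K_i$ nondegenerate by the Hessian perturbation in the proof of Lemma~\ref{lem:generic}, and apply that lemma with $V=O'\setminus\bigcup K_i$. Small perturbations preserve (1).
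\end{proof}

On the ellipsoid, choose a torus-invariant admissible almost complex structure that takes radial directions in $\zeta$ to angular ones and is standard for $|\zeta|\le r_3$. For a suitable function $h$, the function $s-h(|\zeta|)+it$ is then holomorphic. Its level sets, the \emph{pages}, are embedded planes of index two asymptotic to $B$. They are automatically regular.

Extend $J$ from $M$ by this structure, and modify it generically in $O$ so that it is admissible for $\lambda$. A curve other than $\R\times B$ that misses $O$ and the non-standard part of $M$ carries the bounded harmonic function $t$, so it covers a page. Thus a generic such $J$ is regular. Let $\cD$ be the ECH complex of $(Y,\lambda,J)$ in the class $\Gamma$, with $U$ defined by a generic point $o'\in N\cap\operatorname{int}V_B$.

It remains to choose $\theta$. Make the constructions above for a sequence of values $\theta\to0$, with one $J|_M$ that is generic for all of them. The absolute grading of an orbit set is the homotopy class of a plane field obtained by modifying $\xi$ near it, so the gradings on $\cC$ do not depend on $\theta$. Neither do those on $\ECH(Y,\Gamma)$, by \cite{CG}. Identify these gradings with $\Z$. Write $\widehat H$ for the homology of the cone of $U$. Choose $k_0$ and $k_1$ so that $\widehat H(\cD)$ lies in degrees at most $k_0$ and $H(\cC)$ lies in degrees at least $k_1$. We fix $\theta$ with
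\begin{equation}\label{eq:theta}
2/\theta>k_0-k_1+10 .
\end{equation}

\subsection{Holomorphic curves}

We use Hutchings's knot filtration \cite{Hu2}. For $\Theta$ not containing $B$, it is $\cF(B^m\Theta)=m\theta+\lk(\Theta,B)$. An irreducible curve $u\neq\R\times B$ from $B^{m_+}\Theta_+$ to $B^{m_-}\Theta_-$ satisfies
\begin{equation}\label{eq:link}
0\le u\cdot(\R\times B)=\lk(\Theta_+,B)-\lk(\Theta_-,B)+{\textstyle\sum_+}\mathrm{wind}-{\textstyle\sum_-}\mathrm{wind},
\end{equation}
where the sums run over the ends at $B$. An end of multiplicity $k$ has winding number at most $\lfloor k\theta\rfloor$ if it is positive, and at least $\lceil k\theta\rceil$ if it is negative. So $\cF$ does not increase along $u$. If it is unchanged, then $u$ has no ends at $B$ and misses $\R\times B$. Note that $\cF\geq0$, with equality exactly for the orbit sets in $M$.

\begin{lemma}\label{lem:confine}
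Let $u\ne\R\times B$ be an irreducible somewhere injective curve with positive end $B^m\Theta$, where $\Theta\subset M$ and $m\theta<1$. If $u$ meets $N$, it is a page. If $m=0$, it lies in $\R\times M$.
\end{lemma}

\begin{proof}
By \eqref{eq:link}, $u$ misses $\R\times B$, its negative ends lie in $M$, and its ends at $B$ have winding number zero. The asymptotic operator at $B$ is rotation invariant, so $t$ converges at each of these ends. For almost every $t_0$ in the range of $N$, the level set $\{t=t_0\}$ in $u$ is therefore a closed one-manifold. The conjugate function $s-h$ is strictly monotone along it, so it is empty. The open mapping theorem gives the first assertion.

If $m=0$, then $u$ lies in the slab and misses a neighborhood of $B$. It has intersection number zero with all vertical segments across the slab outside $\zeta_0+\epsilon\mathbb D$, so it misses them. As in Section~\ref{sec:contact}, the maximum principle confines it to $\R\times M$.
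\end{proof}

Thus $\cC$ is a subcomplex of $\cD$ on which $U$ vanishes. This gives maps $H(\cC^K)\to\widehat H(\cD^K)$.

\begin{prop}\label{prop:hat}
For some $L_1>L_0$, the image of $\widehat H(\cD^{L_0})$ in $\widehat H(\cD^{L_1})$ lies in the image of $H(\cC^{L_1})$, in degrees at most $k_0$.
\end{prop}

\begin{proof}
Each turn around $B$ costs action $\frac12$ in $N$, so $\cD^{L_0}\subset\cD_{\cF\le2L_0}$. By Lemma~\ref{lem:closed}, the latter complex is generated by orbit sets $B^mB'^d\Theta$ with $\Theta\subset M$. On these, the knot filtration of $B'$ is $\cF/\theta$. So in a current that preserves $\cF$, the components other than $\R\times B$ and $\R\times B'$ have all their ends in $M$. By Lemma~\ref{lem:confine}, each graded piece for $\cF$ is a copy of $\cC$.

The degrees of this copy are shifted by the ECH index of $B^mB'^d$ in the ellipsoid, which is
\[
2\,\#\{(m',d')\in\Z_{\ge0}^2:m'\theta+d'<m\theta+d\}\ \ge\ 2\cF/\theta .
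\]
By \eqref{eq:theta}, the inclusions $\cD_{\cF<1-\theta}\subset\cD_{\cF<1}\subset\cD_{\cF\le2L_0}$ induce isomorphisms on homology in degrees at most $k_0+2$.

A current counted by $U$ consists of trivial cylinders and one curve through $(0,o')$. On $\cD_{\cF<1}$, this curve is the page through that point, by Lemma~\ref{lem:confine}. Hence $U(B^m\Theta)=B^{m-1}\Theta$ for $1\le m<1/\theta$, and there is an exact sequence
\[
0\to\cC\to\cD_{\cF<1}\xrightarrow{\,U\,}\cD_{\cF<1-\theta}\to0 .
\]
It follows that $H(\cC)\to\widehat H(\cD_{\cF\le2L_0})$ is onto in degrees at most $k_0$. Since $\cD^{L_0}$ is finite dimensional, only finitely many chains are needed to exhibit this for its cycles. Take $L_1$ larger than their actions.
\end{proof}

\section{The Seiberg--Witten flow}\label{sec:sw}

\subsection{Background}

The pair $(\lambda,J)$ determines a metric and a splitting $E\oplus(E\otimes\xi)$ of the spinor bundle. Write $\psi_E$ for the first component of a spinor. Taubes's equations, with parameter $r$, are the Seiberg--Witten equations with an exact perturbation. We view them as a downward gradient flow on $-Y$. At a critical point $(a,\psi)$, the functional takes the value
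\[
\cL=\tfrac12\bigl(r\cE-\mathrm{cs}(a)\bigr),\qquad \cE=i\int_Y\lambda\wedge F_a .
\]
Let $X$ be the Conley index of a finite dimensional approximation, which represents $\SWF(-Y,\s)$ \cite{Ma}. We always shift degrees to agree with the ECH grading.

Fix $L$ that is not the action of an orbit set, and call a critical point \emph{low} if $\cE<2\pi L$. We use four results. The first two are a priori estimates and require no transversality for the Seiberg--Witten equations or for $J$, except to define the grading in (S1). They hold uniformly over compact families $(\lambda_\sigma,J_\sigma)$ in which the orbits of action at most $L$ and their actions are fixed, and these orbits stay nondegenerate.

\smallskip\noindent\textbf{(S1)} (\cite[Lemma 2.4, Proposition 5.1]{T1}, \cite[I, Proposition 4.10]{T2}.) There is a constant $c_0$ such that, for large $r$, irreducible critical points satisfy
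\[
\cE\ge-c_0,\qquad|\mathrm{cs}|\le c_0r^{2/3}(1+|\cE|)^{4/3},\qquad|\mathrm{gr}-\mathrm{cs}/4\pi^2|\le c_0r^{31/16}.
\]
The reducible has $\cL\ge r^2/c_0$.

\smallskip\noindent\textbf{(S2)} (\cite[IV]{T2}, \cite[Proposition 7.1]{HT}.) Fix $c_1,\delta>0$ and let $r$ be large. Each low critical point is irreducible and has a \emph{label}. This is an orbit set $\Theta$ of class $\Gamma$ and action less than $L$, such that $\psi_E$ vanishes only within distance $\delta$ of $\Theta$, with the multiplicities of $\Theta$. If a trajectory starts at a low point and $\cL$ drops by at most $c_1r$, then it ends at a low point. There is then a broken holomorphic current from the first label to the second, and the zeros of $\psi_E$ lie within distance $\delta$ of its image in $Y$.

\smallskip\noindent\textbf{(S3)} (\cite[I and V]{T2}, \cite[Section 3]{HT}, \cite{CG}.) A generic pair $(\lambda,J)$ is joined to an \emph{$L$-flat} pair by a family as above, supported in small neighborhoods of the orbits of action less than $L$. Take the $L$-flat pair, large $r$, and a small generic perturbation. Then labelling is a grading-preserving bijection from the low points to the generators of $\cD^L$. It identifies the differentials, and it identifies $U$ with the count of index two trajectories with $\psi_E(0,o')=0$. The resulting map $H(\cD^L)\to\check{\mathit{HM}}(-Y,\s)$ is induced by $\cD^L\subset\cD$ followed by Taubes's isomorphism.

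\smallskip\noindent\textbf{(S4)} (\cite{LM}.) Take a generic perturbation, a bounded range of degrees, and a large approximation. Then the critical points, their gradings, the index one trajectories, and the index two trajectories cut down by a transverse section correspond to those of the approximate flow. This identifies $\check{\mathit{HM}}(-Y,\s)$ with $\widetilde H^{S^1}_*(X)$. (An exact perturbation only changes the reference connection in the Dirac operator.)

\subsection{An equivariant model}

Let $G=\Z/2$. The next proposition puts an involution on a model of $\cC$, even though $J$ is not symmetric.

\begin{prop}\label{prop:model}
There is a complex $P$ of $\F[G]$-modules, quasi-isomorphic over $\F[G]$ to the reduced chains on $X$ with the action of $I$, and there are subcomplexes $P(\Lambda)$ for all downward closed $\Lambda\subset\cA$, such that:
\begin{enumerate}
\item $P(\emptyset)=0$, $P(\cA)=P$, and the involution takes $P(\Lambda)$ to $P(\bar\Lambda)$;
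\item for $\Lambda'\subset\Lambda$ we have $P(\Lambda')\subset P(\Lambda)$, and there is a graded isomorphism $H(P(\Lambda)/P(\Lambda'))\cong H(\cC(\Lambda\setminus\Lambda'))$, compatible with inclusions of pairs and with connecting maps.
\end{enumerate}
\end{prop}

\begin{proof}
Take $L$ larger than $L_1$, $k_0+3$ and the actions of the $K_i$. Choose a compatible complex structure $J_0$ on $\xi$ that anticommutes with $d\tau$. Let $(\lambda_\sigma,J_\sigma)$, $\sigma\in[0,1]$, be a path from $(\lambda,J_0)$ to $(\lambda,J)$, followed by the path in (S3).

At $\sigma=0$ the metric is invariant. The real structure $I$ is antilinear and $\tau$ reverses the Reeb field, so $I$ preserves $E$. It also preserves the equations, and takes the label $\Theta$ to $\tau(\Theta)$ with its Reeb orientation. Turning off the exact perturbation is an equivariant continuation, so $X$ has the same $G$-stable type as in \cite{KMT}.

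\emph{Step 1: attractors.} For $K\le L$, let $\cP^K$ be the set of labels of action less than $K$. Let $\cP^K(\Lambda)$ consist of those that lie in $M$ and have class in $\Lambda$. Each of these sets is closed under passing from the positive to the negative end of a broken $J_\sigma$-holomorphic current. Indeed, the action does not increase, and \eqref{eq:link} keeps the negative end in $M$. Finally, the coefficient of $\mu_i$ in $[\Theta]-[\Theta']$ is the intersection number with $\R\times K_i$, which is non-negative.

Let $r$ be large, and choose a regular value $-c$ of $\cL$ with $(c_0+1)r\le c\le(c_0+2)r$. By (S1), low points satisfy $-c<\cL\le(\pi L+1)r$. A critical point with $\cL<-c$ is irreducible and has $\mathrm{cs}\ge r(1+|\cE|)$. The second estimate in (S1) then gives $\mathrm{cs}\ge r^2/c_0^3$. After a small generic perturbation, the third estimate shows that such points have degree greater than $L+1$. Let $X'$ be the index of the repeller $\{\cL>-c\}$. By (S4), the quotient map $X\to X'$ is an isomorphism on ordinary and $S^1$-equivariant homology in degrees at most $L$.

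Let $\cP$ be one of our sets of labels. By (S2), the trajectories with both ends labelled by $\cP$ form an attractor within this repeller. These decompositions pass to large finite dimensional approximations, because approximate trajectories converge to broken genuine ones. Choosing an index filtration \cite{Fr}, we obtain indices $X(\cP)\subset X'$. At $\sigma=0$ we choose it to be equivariant under $S^1\rtimes G$; compare \cite{Fl}.

\emph{Step 2: continuation.} The decompositions persist for nearby $\sigma$, and changing $c$ does not affect the homology of $X'$ in degrees at most $L$. By continuation \cite{Fr} and compactness of $[0,1]$, the homologies of the quotients $X(\cP)/X(\cP')$ and the maps among them are independent of $\sigma$. So are the maps to the homology of $X'$, in degrees at most $L$.

We compute at $\sigma=1$, using (S3) and (S4). The circle acts freely near the low attractor, and the Morse complex of the quotient is $\cD^L$. So $\widetilde H^{S^1}_*(X(\cP)/X(\cP'))$ is the homology of the corresponding subquotient of $\cD^L$. The chain complex of a circle bundle is the cone of the cap product with the zero set of a section. Using the section $\psi_E(o')$, we get
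\[
\widetilde H_*(X(\cP^K))\cong\widehat H(\cD^K),
\]
and similarly for the other $\cP$, compatibly with inclusions.

\emph{Step 3: a slice.} A $J_\sigma$-holomorphic current between orbit sets in $M$ misses the interior of $V_B$. To see this, recall that it has no ends in $V_B$ and misses $\R\times B$. Its intersection with the torus $\partial V_B$ is therefore null-homologous in that torus. The form $\lambda_\sigma=\lambda$ is closed on the torus, so the part of the current in $V_B$ has zero $d\lambda_\sigma$-area. It would have to lie in trivial cylinders, and there are none available.

Choose a fixed point $o\in B$ and a real vector in $E_o$. By (S2), $\psi_E$ has no zeros along a path from $o$ to $o'$, throughout the attractor of $\cP^L(\cA)$. Represent the index of this attractor in a small neighborhood of it. The condition $\psi_E(o)\in\R_{>0}$ cuts out a $G$-invariant slice for the circle action. We obtain spaces $Z^K(\Lambda)$ with
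\[
X(\cP^K(\Lambda))\simeq S^1_+\wedge Z^K(\Lambda),\qquad I(Z^K(\Lambda))=Z^K(\bar\Lambda),
\]
together with a $G$-map $Z^L(\cA)\to X'$. By Step 2,
\begin{equation}\label{eq:Z}
H_*(Z^K(\Lambda),Z^K(\Lambda'))\cong H(\cC^K(\Lambda\setminus\Lambda')),
\end{equation}
naturally in $K$ and in the pair. The map from $\widetilde H_*(Z^K(\cA))$ to $\widetilde H_*(X(\cP^K))$ is the map $H(\cC^K)\to\widehat H(\cD^K)$ of Section~\ref{sec:closing}.

By Lemma~\ref{lem:uniform} and the Gysin sequence, $\widetilde H_*(X(\cP^{L_0}))\to\widetilde H_*(X')$ is onto in degrees at most $k_0$. Proposition~\ref{prop:hat} now shows that
\begin{equation}\label{eq:onto}
\widetilde H_*(Z^{L_1}(\cA))\to\widetilde H_*(X')\quad\text{is onto in degrees at most }k_0 .
\end{equation}
Note that $L_1$ does not depend on $L$.

\emph{Step 4: the limit.} Carry out Steps 1--3 for a sequence $L\to\infty$, and fix a non-principal ultrafilter on this sequence. The degreewise ultraproduct of chain complexes is exact, so it commutes with homology. It also returns $V$ on a constant sequence of finite groups $V$.

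Let $P^K(\Lambda)$ be the ultraproduct of the reduced singular chains on the spaces $Z^K(\Lambda)$, and let $P(\Lambda)=\bigcup_KP^K(\Lambda)$. Property (1) is clear. Property (2) follows from \eqref{eq:Z}, since each $\cC^K$ is finite and homology commutes with direct limits.

The complex $P$ maps equivariantly to the ultraproduct $P''$ of the chains on the spaces $X'$. By Step 1, $P''$ is quasi-isomorphic over $\F[G]$ to the ultraproduct of the chains on the spaces $X$. These all have the same $G$-stable type, and suspension by a representation only shifts the chain complex over $\F[G]$. So a single free resolution maps quasi-isomorphically to each of them, and hence to their ultraproduct.

The homology of $X$ lies in degrees at most $k_0$, so $H(P)\to H(P'')$ is onto by \eqref{eq:onto}. Its source is $H(\cC)$, which has dimension $\dim\HF(Y,\s)$ by Lemma~\ref{lem:cgh}. Its target has the same dimension, by (S4) and the ordinary isomorphism \cite{KLT,CGH1,T2}. Hence $P\to P''$ is a quasi-isomorphism.
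\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Proposition~\ref{prop:model} shows that $H(\cC(\{A\}))\cong H(\cC(\{\bar A\}))$ as graded groups. So the non-empty finite set $\{A(\x)\}$ is invariant under $A\mapsto\bar A$. By \eqref{eq:A}, the vector $A(R\x)-\overline{A(\x)}\in\Z^n$ is independent of $\x$. Translation by this vector preserves our finite set, so the vector is zero. Thus
\[
A(R\x)=\overline{A(\x)},\qquad g(R\x)=g(\x).
\]
In particular, the subcomplexes $P(\Lambda_k)$ are $G$-invariant. The involution takes $e_\x$ to $e_{R\x}$, since each is the only non-zero element of its group. By Proposition~\ref{prop:cellular}, the cellular complex of the filtration $P(\Lambda_k)$ is $(\CF,\partial)$, graded by $g$, with $G$ acting by $R$.

Divide $P$ by the acyclic subcomplex $P(\Lambda_k)$, $k\ll0$. The chains of degree $k$ in $P(\Lambda_k)$ whose boundary lies in $P(\Lambda_{k-1})$, taken over all $k$, form an invariant subcomplex. As in the usual proof that cellular and singular homology agree, it maps quasi-isomorphically both to $P$ and to the cellular complex. We conclude that $(\CF,R)$ is quasi-isomorphic over $\F[G]$ to the reduced chains on $(X,I)$.

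Reversing the flow shows that $\SWF(Y,\s)$ is equivariantly dual to $X$, and that $\SWF_R(Y,\tau,\s)$ is dual to $X^I$. Finite dimensional $\F[G]$-modules are self-dual, so (1) follows.

For (2), take $G$-equivariant homology in a single large degree. For $X$, the localization theorem gives a group of dimension $\dim\widetilde H_*(X^I)$. For $\CF$, the standard periodic resolution gives $H(\CF,\partial+1+R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first isomorphism follows from Proposition~\ref{prop:hendricks} and Theorem~\ref{thm:equiv}(2). The second is Xiao's theorem \cite{Xi}.
\end{proof}

\begin{thebibliography}{CGHH}
\bibitem[BLY]{BLY} J. Baldwin, Z. Li and F. Ye, \emph{Sutured instanton homology and Heegaard diagrams}, Compos. Math. 159 (2023).
\bibitem[BGX]{BGX} F. Binns, G. Guth and Y. Xiao, \emph{Real sutured Heegaard Floer homology}, arXiv:2607.11082.
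\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).
\bibitem[C\"O]{CO} M. Cengiz and F. \"Ozt\"urk, \emph{Every real 3-manifold is real contact}, 2021.
\bibitem[CGH0]{CGH0} V. Colin, P. Ghiggini and K. Honda, \emph{Embedded contact homology and open book decompositions}, arXiv:1008.2734.
\bibitem[CGH1]{CGH1} V. Colin, P. Ghiggini and K. Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology I--III}, Publ. Math. IH\'ES 139 (2024).
\bibitem[CGH2]{CGH2} V. Colin, P. Ghiggini and K. Honda, \emph{Sutured Heegaard Floer and embedded contact homologies are isomorphic}, arXiv:2403.16492.
\bibitem[CGHH]{CGHH} V. Colin, P. Ghiggini, K. Honda and M. Hutchings, \emph{Sutures and contact homology I}, Geom. Topol. 15 (2011).
\bibitem[CG]{CG} D. Cristofaro-Gardiner, \emph{The absolute gradings on embedded contact homology and Seiberg--Witten Floer cohomology}, Algebr. Geom. Topol. 13 (2013).
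\bibitem[El]{El} Y. Eliashberg, \emph{Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. 98 (1989).
\bibitem[Fl]{Fl} A. Floer, \emph{A refinement of the Conley index and an application to the stability of hyperbolic invariant sets}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem[Fr]{Fr} R. Franzosa, \emph{Index filtrations and the homology index braid for partially ordered Morse decompositions}, Trans. AMS 298 (1986); \emph{The continuation theory for Morse decompositions and connection matrices}, Trans. AMS 310 (1988).
\bibitem[GM1]{GM1} G. Guth and C. Manolescu, \emph{Real Heegaard Floer homology}, arXiv:2504.09034.
\bibitem[GM2]{GM2} G. Guth and C. Manolescu, \emph{Naturality in real Heegaard Floer theory}, arXiv:2608.00256.
\bibitem[He]{He} K. Hendricks, \emph{A note on real Heegaard Floer homology and localization}, arXiv:2508.03897.
\bibitem[HLS]{HLS} K. Hendricks, R. Lipshitz and S. Sarkar, \emph{A flexible construction of equivariant Floer homology and applications}, J. Topol. 9 (2016).
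\bibitem[Hu1]{Hu1} M. Hutchings, \emph{Lecture notes on embedded contact homology}, Bolyai Soc. Math. Stud. 26 (2014).
\bibitem[Hu2]{Hu2} M. Hutchings, \emph{Mean action and the Calabi invariant}, J. Mod. Dyn. 10 (2016).
\bibitem[Hu3]{Hu3} M. Hutchings, \emph{Quantitative embedded contact homology}, J. Differential Geom. 88 (2011).
\bibitem[HT]{HT} M. Hutchings and C. H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. 17 (2013).
\bibitem[KPT]{KPT} S. Kang, J. Park and M. Taniguchi, \emph{Cables of the figure-eight knot via real Fr{\o}yshov invariants}, 2024.
\bibitem[KMT]{KMT} H. Konno, J. Miyazawa and M. Taniguchi, \emph{Involutions, links, and Floer cohomologies}, J. Topol. 17 (2024).
\bibitem[KLT]{KLT} \c C. Kutluhan, Y.-J. Lee and C. H. Taubes, \emph{HF$=$HM I--V}, Geom. Topol. 24 (2020).
\bibitem[Li1]{Li1} J. Li, \emph{Monopole Floer homology and real structures}, arXiv:2211.10768.
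\bibitem[Li2]{Li2} J. Li, \emph{Real monopole Floer homology and the Alexander polynomial}, arXiv:2611.14806.
\bibitem[LM]{LM} T. Lidman and C. Manolescu, \emph{The equivalence of two Seiberg--Witten Floer homologies}, Ast\'erisque 399 (2018).
\bibitem[LO]{LO} R. Lipshitz and P. Ozsv\'ath, \emph{Real bordered Floer homology}, arXiv:2604.20565.
\bibitem[Ma]{Ma} C. Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003).
\bibitem[Mi]{Mi} J. Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.
\bibitem[MPT]{MPT} J. Miyazawa, J. Park and M. Taniguchi, \emph{A satellite formula for real Seiberg--Witten Floer homotopy types}, arXiv:2504.03270.
\bibitem[Ro]{Ro} B. Roso, \emph{Seiberg--Witten Floer spectra and contact structures}, arXiv:2205.13059.
\bibitem[Sa]{Sa} S. Sarkar, \emph{Grid diagrams and shellability}, Homology Homotopy Appl. 14 (2012).
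\bibitem[SW]{SW} S. Sarkar and J. Wang, \emph{An algorithm for computing some Heegaard Floer homologies}, Ann. of Math. 171 (2010).
\bibitem[SS]{SS} P. Seidel and I. Smith, \emph{Localization for involutions in Floer cohomology}, Geom. Funct. Anal. 20 (2010).
\bibitem[Sr]{Sr} E. Srivastava, \emph{Absolute $\Z/2$ gradings in real Heegaard Floer homology}, arXiv:2602.21385.
\bibitem[T1]{T1} C. H. Taubes, \emph{The Seiberg--Witten equations and the Weinstein conjecture}, Geom. Topol. 11 (2007).
\bibitem[T2]{T2} C. H. Taubes, \emph{Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol. 14 (2010).
\bibitem[Xi]{Xi} Y. Xiao, \emph{The equivalence between two real Seiberg--Witten Floer homologies}, arXiv:2510.03709.
\end{thebibliography}
\end{document}
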